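\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{hyp}[thm]{Hypothesis}
\newcommand{\e}{\epsilon}
\newcommand{\la}{\lambda}
\newcommand{\Si}{\Sigma}
\newcommand{\g}{\mathsf g}
\newcommand{\bn}{\mathbf n}
\newcommand{\Aa}{\mathbb A}
\newcommand{\RR}{\mathbb R}
\newcommand{\Rt}{\mathrm R}
\newcommand{\Ad}{\mathrm A}
\newcommand{\mm}{\mathfrak m}
\newcommand{\CC}{\mathcal C}
\newcommand{\FF}{\mathcal F}
\newcommand{\HH}{\mathcal H}
\newcommand{\KK}{\mathcal K}
\newcommand{\NN}{\mathcal N}
\newcommand{\Rm}{\mathcal R}
\newcommand{\Sh}{\mathcal S}
\newcommand{\UU}{\mathcal U}
\newcommand{\YY}{\mathcal Y}
\DeclareMathOperator{\Op}{Op}

\title{Thermalization of the Hubbard Model on the Bethe Lattice:\\ Control of the Correlations for All Times}
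\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\bf Abstract.}
We prove approach to thermal equilibrium for a closed, homogeneous, interacting quantum system: the Hubbard model on a regular tree of any fixed degree at least three, with a fixed small coupling $\la\ne0$. The initial state is quasi-free, with an arbitrary $C^1$ occupation function taking values in $(0,1)$. As $t\to\infty$ the state converges to a KMS state of the interacting dynamics, with the initial densities of particles and energy. As $\la\to0$ the evolution follows the nonlinear quantum Boltzmann equation, uniformly in $t\in[0,\infty)$.

\noindent The proof rests on a geometric bound for correlation errors of every order, which here measure the failure of Wick's rule.

\medskip\noindent{\bf Keywords.} Approach to equilibrium, Hubbard model, Bethe lattice, quantum Boltzmann equation, correlation error

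\section{Introduction}

\subsection{Approach to equilibrium and kinetic theory}

Consider an infinite quantum lattice system with a local, time-independent Hamiltonian, prepared in a homogeneous state away from equilibrium. Unless there are extra conservation laws, the state is expected to converge to a thermal state with the same densities of particles and energy. To our knowledge this has not been proved for any interacting Hamiltonian of this kind.

Free systems relax to states which are in general not thermal \cite{LR}. Theorems on \emph{return} to equilibrium treat local perturbations of a thermal state, so that the final temperature is present from the start \cite{BM,JP}. Some solvable circuits, which have no conserved energy, relax to infinite temperature \cite{PBCP}. For homogeneous Hamiltonian systems there are structural results and conditional criteria; see \cite{JPS}.

For fermions with weak coupling $\la$, the expected mechanism is a quantum Boltzmann equation on the time scale $\la^{-2}$ \cite{Hu,ESY,LS,FLMS}. The available results include term by term convergence \cite{BCEP}, a derivation conditional on regularity bounds \cite{CH}, the emergence of collision terms near a Fermi ball \cite{CC}, and the kinetic damping of time correlations \cite{MNST}. Even a derivation on all bounded kinetic intervals would leave open the limit $t\to\infty$ at fixed $\la$. Thermalization of the Hubbard model is supported by perturbative and numerical work in infinite dimension \cite{MK,EKW}.

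\subsection{Result on the Bethe lattice}

We solve the problem for the weakly coupled Hubbard model on a regular tree. The Hamiltonian is deterministic, there is no reservoir, and the degree is not sent to infinity. If $\omega_t$ is the state at time $t$, we show that
\[
\lim_{t\to\infty}\omega_t=\text{a KMS state of the interacting dynamics}
\]
for every sufficiently small $\la\neq0$. We also derive the kinetic equation, with an error that is small uniformly in time.

\subsection{Strategy: correlation errors on a tree}

Our approach has a parallel in the analysis of hard spheres by Pulvirenti and Simonella \cite{PS}. They write the state as a factorized part corrected by \emph{correlation errors}. The factorized part is built from the particle system itself, not from the kinetic equation. The error of order $k$ is shown to be geometrically small in $k$, by combining an economical graph expansion with a gain for each correlated particle. The comparison with the Boltzmann equation comes last. A related decomposition underlies the long-time theorem of Deng, Hani and Ma \cite{DHM}.

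We borrow the term correlation error from \cite{PS}, with Wick's rule in place of factorization. A branch of the tree acts on its base point through a Gaussian part and a sum of errors $E_k$. When an error is passed across an edge, each of its $k$ fields gains a factor $q^{-1/2}$, while only $q$ branches are added. Hence all errors with $k\geq4$ contract, whatever the length of the time interval. Only $k=2$ is marginal. We absorb it in the Gaussian part, whose equation turns out to be a small perturbation of the Boltzmann equation.

We also use the Keldysh contour \cite{Ke}, the cavity recursion on trees \cite{AAT,LSS}, self-energy counterterms \cite{FT}, the fermionic tree expansion \cite{GK,Le}, and the determinant bound of \cite{dSPS}.

\subsection{Plan of the paper}

Section 2 contains the model and the theorems. Section 3 introduces the Gaussian fields around which we expand. The proof is in Section 4 and is outlined in Section 4.2. Three appendices treat the kinetic equation, an algebraic identity and the graph expansion.

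\section{Assumptions and main results}

\subsection{The Hubbard model}

Let $\mathbb T$ be the infinite tree of degree $q+1$, with $q\ge2$, and let $h$ be $q^{-1/2}$ times its adjacency operator. The spectrum of $h$ is $J=[-2,2]$. Let $\mathfrak A$ be the CAR algebra generated by $a_{x\sigma}$, $x\in\mathbb T$, $\sigma\in\{\uparrow,\downarrow\}$, and let $\mathfrak A_0$ be its gauge-invariant subalgebra. With $n_{x\sigma}=a^*_{x\sigma}a_{x\sigma}$, the Hamiltonian
\begin{equation}
H=\sum_{x,y,\sigma}h_{xy}\,a^*_{x\sigma}a_{y\sigma}+\la\sum_x n_{x\uparrow}n_{x\downarrow}=2\sum_x\mathfrak e_x
\end{equation}
generates automorphisms $\alpha_t$ of $\mathfrak A$. Here $\mathfrak e_x$ is the energy per spin at $x$, each hopping term being shared equally between its two ends.

We write $\hat F(\nu)=\int F(t)e^{i\nu t}dt$. An invariant state $\omega$ of $\mathfrak A_0$ is \emph{$\beta$-KMS} if, for all $X_1,X_2\in\mathfrak A_0$, the functions $F^>(t)=\omega(\alpha_t(X_1)X_2)$ and $F^<(t)=\omega(X_2\alpha_t(X_1))$ satisfy
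\begin{equation}\label{kms}
\hat F^<(\nu)=e^{-\beta\nu}\hat F^>(\nu)
\end{equation}
as distributions. This is the usual definition of thermal equilibrium \cite{BR}.

\subsection{Quasi-free states and the kinetic equation}

We recall the spherical calculus on $\mathbb T$ \cite{FN}. For $\e=2\cos\vartheta\in J$, $0\le\vartheta\le\pi$, set
\[
\rho_m(\e)=\frac{\sin m\vartheta}{\pi},\qquad U_r(\e)=\frac{\sin(r+1)\vartheta}{\sin\vartheta},\qquad P_r=q^{r/2}\big(U_r-q^{-1}U_{r-2}\big),
\]
with the convention $U_{-1}=U_{-2}=0$. Then $P_r(h)$ is the operator of summation over the sphere of radius $r$. Let $d_r$ be the size of this sphere and $\phi_r=P_r/d_r$. If $x,y$ are at distance $r$, then
\begin{equation}\label{sph}
F(h)_{xy}=\int_JF\phi_r\,d\mu,\qquad \phi_r\,d\mu=q^{-r/2}\sum_{j\ge0}q^{-j}\rho_{r+1+2j}\,d\e ,
\end{equation}
where $\mu$ is the spectral measure of $h$ at a vertex.

For $F:J\to[0,1]$, let $\omega_F$ be the gauge-invariant quasi-free state with $\omega_F(a^*_{y\sigma'}a_{x\sigma})=\delta_{\sigma\sigma'}F(h)_{xy}$. The \emph{quantum Boltzmann equation} of the model is
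\begin{equation}\label{BE}
\partial_\tau f=Q(f):=(1-f)\,Q^+[f]-f\,Q^-[f].
\end{equation}
Here $Q^-[f]=Q^+[1-f]$ and, with $f_i=f(\e_i)$,
\begin{align*}
Q^+[f](\e)&=2\pi\int_{J^3}\Phi\;\delta(\e+\e_1-\e_2-\e_3)\,(1-f_1)f_2f_3\;d\mu^{\otimes3},\\
\Phi&=\sum_{r\ge0}d_r\,\phi_r(\e)\phi_r(\e_1)\phi_r(\e_2)\phi_r(\e_3).
\end{align*}
The equation conserves $\mm(f)=\int(1,\e)f\,d\mu$. The Fermi--Dirac functions
\[
f_p(\e)=(1+e^{\beta\e-\zeta})^{-1},\qquad p=(\beta,\zeta)\in\RR^2,
\]
are stationary.

\subsection{Results}

\begin{hyp}\label{hyp}
The initial state is $\omega_{f_0}$, where $f_0\in C^1(J)$ and $0<f_0<1$.
\end{hyp}

Set $\omega_t=\omega_{f_0}\circ\alpha_t$. Let $f(\tau)$ solve \eqref{BE} with datum $f_0$. Let $f_\infty=f_{p_\infty}$, $p_\infty=(\beta_\infty,\zeta_\infty)$, be the unique Fermi--Dirac function with $\mm(f_\infty)=\mm(f_0)$.

\begin{thm}[thermalization]\label{thm1}
Let $q\ge2$ and assume Hypothesis \ref{hyp}. There is $\la_0=\la_0(q,f_0)>0$ such that, for $0<|\la|<\la_0$, the limit
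\[
\omega_\infty(X)=\lim_{t\to\infty}\omega_t(X)
\]
exists for every $X\in\mathfrak A$. On $\mathfrak A_0$ it is a $\beta_\la$-KMS state of the interacting dynamics, for some $\beta_\la\in\RR$. It has the same densities of particles and energy as $\omega_{f_0}$. Moreover $\beta_\la\to\beta_\infty$ as $\la\to0$.
\end{thm}

\begin{thm}[kinetic limit, uniformly in time]\label{thm2}
Under the same assumptions, for every $X\in\mathfrak A$,
\[
\lim_{\la\to0}\ \sup_{t\ge0}\,\big|\omega_t(X)-\omega_{f(\la^2t)}(X)\big|=0 .
\]
\end{thm}

\subsubsection*{Comments on the result}

(1) The datum need not be close to equilibrium, and no time average is taken. Since the band is bounded, $\beta_\la$ may have either sign.

\smallskip\noindent(2) The temperature is not imposed from infinity. Every site is in the same non-equilibrium state at time zero, and for $\la=0$ this state is stationary.

\smallskip\noindent(3) We obtain no rate in Theorem \ref{thm1}, and we do not claim uniqueness of KMS states. The lattices $\mathbb Z^d$ are not covered; see Section \ref{sec:rem}.

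\section{Propagators and Gaussian fields}

Constants $C,c>0$ depend only on $q$ and $f_0$. Let $\Aa$ be the algebra of restrictions to $J$ of Fourier transforms of $L^1(\RR)$ functions, with the quotient norm $\|\cdot\|$. It contains $C^1(J)$, its Gelfand spectrum is $J$, and multiplication by $e^{i\e v}$ is an isometry. Since $\hat\rho_1(v)=O(|v|^{-3/2})$ and $\rho_m=U_{m-1}\rho_1$,
\begin{equation}\label{disp}
\int_\RR\Big|\int_J\rho_mF\,e^{-i\e v}d\e\Big|\,dv\le Cm^3\|F\| .
\end{equation}

\subsection{Causal kernels}

Fix a horizon $T<\infty$. A contour point is $z=(t,\pm)$ with $t\le T$, and $dz=\pm dt$. The contour order $\prec$ runs forward along the branch $+$ and then backward along the branch $-$. Negative times serve only to encode $f_0$.

A kernel $X(z,z')$ is \emph{causal} if it does not depend on the branch of its later argument. Equivalently, it equals a function $X^>(t,s)$ for $z\succ z'$ and a function $X^<(t,s)$ otherwise. We identify it with the matrix
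\[
\begin{pmatrix}X^\Rt&X^<\\0&X^\Ad\end{pmatrix},\qquad X^\Rt=1_{t>s}(X^>-X^<),\qquad X^\Ad=-1_{t<s}(X^>-X^<).
\]
Composition along the contour becomes the matrix product of integral operators in $dt$. It commutes with restriction to a smaller horizon. Causal kernels may also contain a term $c(t)\delta(t-s)$ times the identity matrix. We write $\|X\|_S$ for the supremum of the $L^1$ norms of the rows and columns of $X$.

\subsection{Dressed propagators}

The free propagator with occupation $F\in\Aa$ is the $\Aa$-valued causal kernel
\[
G^0[F](z,z')=e^{-i\e(t-s)}\big(1_{z\succ z'}-F\big).
\]
Put $G^0=G^0[f_0]$. A \emph{self-energy} is a scalar causal kernel $\Si$ which has finite total mass and vanishes for $t,s\le0$. Its \emph{propagator} is
\[
G=\sum_{n\ge0}(-G^0\Si)^nG^0 .
\]
The series converges uniformly, because retarded and advanced chains are time ordered. The same definition applies to triangular matrices of $\Aa$-valued measures with non-atomic marginals. One has
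\begin{equation}\label{dyson}
(\partial_t+i\e+\Si)G=1=G(\partial_t+i\e+\Si),
\end{equation}
and two propagators satisfy $G=G'-G'(\Si-\Si')G$. Define
\[
f^\Si(\tau)=-G^<(t,t),\qquad \tau=\la^2t.
\]
Subtracting the two equations in \eqref{dyson} gives
\begin{equation}\label{exact}
\partial_\tau f^\Si=\la^{-2}[\Si,G]^<(t,t).
\end{equation}
For an integrable causal convolution kernel $X$, a direct computation gives
\begin{equation}\label{onshell}
\big[X,G^0[F]\big]^<(t,t)=[\hat X,\bn(F)]^<=-(\hat X^\Rt-\hat X^\Ad)F-\hat X^<,\qquad
\bn(F)=\begin{pmatrix}1/2&-F\\0&-1/2\end{pmatrix},
\end{equation}
where $\hat X$ is evaluated at $\e$.

Now set
\[
\Gamma_m=\int\rho_mG\,d\e,\qquad \g=-i\Gamma_1,\qquad \CC_r=\int\phi_rG\,d\mu .
\]

\begin{lem}\label{markov}
For every self-energy, $\Gamma_m=i\g^m$ for all $m\geq1$. Hence $\g\,\CC_r=\CC_r\,\g=q^{1/2}\CC_{r+1}$.
\end{lem}

The first statement is proved in Appendix B. The second follows from it and \eqref{sph}. Integrating \eqref{dyson} against $\rho_1$ and using $\e\rho_1=\rho_2$, we also get
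\begin{equation}\label{ric}
\g\,(i\partial_t+i\Si)=1+\g^2 .
\end{equation}

Second-order perturbation theory will produce the kernels
\begin{equation}\label{sunset}
S_r(z,z')=-\CC_r(z,z')^2\,\CC_r(z',z),\qquad K_r=q^{r/2}(S_r-S_{r+2}),
\end{equation}
which we restrict to $t,s>0$. Let $S_r[F]$ and $K_r[F]$ be the convolution kernels obtained from the same formulas with $G^0[F]$ in place of $G$. Estimate two factors in $L^2$ and one in $L^\infty$, using \eqref{sph}. This shows that $K_r[F]$ and its derivative $K_r'[F]$ are $O(q^{-r})$ in $L^1$, on bounded subsets of $L^\infty(J)$. Put
\[
\Theta[F]=\sum_rU_r\hat K_r[F]=\sum_rP_r\hat S_r[F].
\]
Its entries belong to $\Aa$, and
\begin{equation}\label{theta}
\Theta^\Rt-\Theta^\Ad=Q^++Q^-,\qquad \Theta^<=-Q^+,\qquad Q(F)=[\Theta[F],\bn(F)]^< .
\end{equation}
If $F$ is real, then $\Theta^\Ad=-\overline{\Theta^\Rt}$.

\subsection{The Gaussian field on the tree}\label{sec:gauss}

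Introduce Grassmann generators $\psi_{x\sigma}(m,z)$ and $\bar\psi_{x\sigma}(m,z)$, where $m\ge0$ and the time of $z$ lies in $[0,T]$. They stand for $\g^m\psi_{x\sigma}$ and $\bar\psi_{x\sigma}\g^m$, and the physical fields have $m=0$. Let $\mathbb E$ be defined by Wick's rule with
\[
\mathbb E\big[\psi_{x\sigma}(m,z)\bar\psi_{y\sigma'}(m',z')\big]=\delta_{\sigma\sigma'}\,(\g^m\CC_r\g^{m'})(z,z'),\qquad r=\mathrm{dist}(x,y).
\]
At $z=z'$ we take the component $<$, which corresponds to normal ordering.

On a single site consider the covariances
\[
\mathsf C_{mm'}=q^{(m+m')/2}\CC_{m+m'},\qquad \mathsf D_{mm'}=q^{(m+m')/2}(\CC_{m+m'}-\CC_{m+m'+2}).
\]
Write $e^{\Delta_{\mathsf C}}$ and $e^{\Delta_{\mathsf D}}$ for the corresponding Gaussian convolutions. Let $\Sh$ be the substitution which raises the index $m$ of each generator by one and multiplies that generator by $q^{-1/2}$. Then
\begin{equation}\label{inter}
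e^{\Delta_{\mathsf C}}\Sh=\Sh\,e^{\Delta_{\mathsf C-\mathsf D}} .
\end{equation}

Let $y$ be a neighbour of $x$. By Lemma \ref{markov}, the differences $\psi_y-\Sh\psi_x$ and $\bar\psi_y-\Sh\bar\psi_x$ have covariance $\mathsf D$. They have zero covariance with every field on the $x$ side of the edge. This gives the \emph{Markov property}: when a functional $F(\psi_y)$ multiplies functionals on the $x$ side, it may be replaced under $\mathbb E$ by $(\Sh e^{\Delta_{\mathsf D}}F)(\psi_x)$.

\section{Proof}

\subsection{Basic estimates}

Let $L(\tau)=Q'(f(\tau))$. The next proposition is proved in Appendix A.

\begin{prop}\label{kin}
Equation \eqref{BE} has a global solution in $\Aa$, with $0<f<1$ and
\[
\|f(\tau)-f_\infty\|+\|\partial_\tau f(\tau)\|\le Ce^{-c\tau}.
\]
One has $Q^\pm[f_\infty]>0$ on $J$. If $\partial_\tau u=L(\tau)u+F$ and $u(0)=0$, then on any interval starting at $0$
\begin{equation}\label{stab}
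\sup_\tau\|u\|\le C\Big(\sup_j\int_{j-1}^j\|F\|\,d\tau+\sup_\tau|\mm(u)|\Big).
\end{equation}
For $u$ bounded on $[0,\infty)$, the same inequality holds with upper limits at infinity in place of the three suprema.
\end{prop}

Divide time into the blocks $I_0=(-\infty,0]$ and $I_j=\la^{-2}(j-1,j]$, $j\ge1$, intersected with $(-\infty,T]$. For $\Aa$-valued kernels put $|X|_{ij}=\iint_{I_i\times I_j}\|X\|$ and
\[
[G]_{ij}=\sup_{I_i\times I_j}\|G\|+\sup_{\substack{t\in I_i\\ \|F\|\le1}}\int_{I_j}\Big|\int\rho_1FG(t,s)\,d\e\Big|ds+\sup_{\substack{s\in I_j\\ \|F\|\le1}}\int_{I_i}\Big|\int\rho_1FG(t,s)\,d\e\Big|dt .
\]
Let $M(X)$ and $N(G)$ be the suprema of the row and column sums of these two matrices. The definitions give
\begin{equation}\label{alg}
\begin{gathered}
N(GXG')\le C\,N(G)M(X)N(G'),\qquad M(\Gamma_mX)+M(X\Gamma_m)\le Cm^3N(G)M(X),\\
\|\Gamma_m\|_S+\sup|\Gamma_m|\le Cm^3N(G).
\end{gathered}
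\end{equation}
Also $M(X)\le\la^{-2}\|X\|_S$ if $X$ is supported in $t,s>0$.

For a family $k(\tau,v)$ of convolution kernels, define
\[
\Op(k)(t,s)=\la^21_{t,s>0}\,k(\la^2s,t-s),\qquad |\!|\!|k|\!|\!|=\int\sup_\tau|k(\tau,v)|\,dv .
\]
Then $M(\Op k)\le|\!|\!|k|\!|\!|$.

Write $\Theta(\tau)=\Theta[f(\tau)]$. Let $\bar G$ be the propagator of the time-local kernel $\Si^{\rm kin}=\la^21_{t>0}\Theta(\la^2t)\delta(t-s)$. By \eqref{BE} and \eqref{theta}, with $\tau=\la^2t_+$ and $\tau'=\la^2s_+$,
\begin{equation}\label{barG}
\begin{gathered}
\bar G^\Rt=1_{t>s}\,e^{-i\e(t-s)}e^{-\int_{\tau'}^\tau\Theta^\Rt},\qquad
\bar G^\Ad=-1_{t<s}\,e^{-i\e(t-s)}e^{\int_\tau^{\tau'}\Theta^\Ad},\\
\bar G^<=-\bar G^\Rt f(\tau')+f(\tau)\bar G^\Ad .
\end{gathered}
\end{equation}

\begin{lem}\label{dom}
For each $F\in\Aa$ there is a function $\chi_F$, independent of $\la$, such that $\|\chi_F\|_{L^1\cap L^\infty}\le C\|F\|$ and
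\[
\Big|\int\rho_1F\bar G(t,s)\,d\e\Big|\le e^{-c|\tau-\tau'|}\chi_F(t-s).
\]
Moreover $N(\bar G)\le C$.
\end{lem}

\begin{proof}
For either sign of $t-s$, write $\bar G=e^{-i\e(t-s)}b(\tau_0,\ell)$, with $\tau_0=\min(\tau,\tau')$ and $\ell=|\tau-\tau'|$. The real part of $\Theta^\Rt[f_\infty]$ is positive on $J$, and $\Theta(\tau)$ converges exponentially. The spectral radius formula gives $\|b\|\le Ce^{-2c\ell}$. The same bound holds for $\partial_\ell b$. The derivatives $\partial_{\tau_0}b$ and $\partial_{\tau_0}\partial_\ell b$ obey it with an extra factor $e^{-c\tau_0}$.

Thus $e^{c\ell}b$ is the distribution function of an $\Aa$-valued measure of finite variation on $[0,\infty)^2$. Apply \eqref{disp} under the integral with respect to this measure.
\end{proof}

\subsection{Plan of the proof}

{\bf Step 1.} Given $\Si$, we solve the recursion for the correlation errors. This produces a counterterm $\FF(\Si)$.

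\smallskip\noindent{\bf Step 2.} If $\Si=\FF(\Si)$, the resulting expectations are those of the Hubbard dynamics.

\smallskip\noindent{\bf Step 3.} We solve $\Si=\FF(\Si)$ for all times, near the kinetic solution. The exact conservation laws control the two neutral directions. This proves Theorem \ref{thm2}.

\smallskip\noindent{\bf Step 4.} We construct a stationary solution with KMS symmetry and the right densities. The solution of Step 3 converges to it, which proves Theorem \ref{thm1}.

\subsection{Step 1: The correlation errors}

In this step we assume $N(G)+M(\Si)\le A_0$. Constants $C'$ may depend on $A_0$, but not on $T$ or $\la$.

A functional of the fields at one site is a sum of integrals of monomials against complex measures in their time variables. Give a monomial with indices $m_1,\dots,m_k$ the weight $\xi^kq^{(m_1+\dots+m_k)/8}$. Multiply this weight by the largest $L^\infty$ norm of a one-time marginal density of the total variation of its measure. The sum over $k\geq1$ and over all discrete labels defines $\|F\|_\xi$.

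The norm $\|F\|'_\xi$ is defined in the same way with the total mass of each measure, and it includes the constant term. For $T<\infty$ the primed norm defines a Banach algebra, in which exponentials are taken. We write $F_k$ for the part of degree $k$, and $\mathcal E^{\rm tr}$ for truncated Gaussian convolutions.

\begin{lem}[graph expansion]\label{tree}
There are $\gamma,\kappa\le C'$ such that, for each of the covariances $\mathsf C$, $\mathsf D$, $\mathsf C-\mathsf D$ and every even $F$,
\begin{gather*}
\|e^{\pm\Delta}F\|_\xi\le\|F\|_{\xi+\gamma},\qquad
\tfrac1{n!}\|\mathcal E^{\rm tr}(F;\dots;F)\|_\xi\le\kappa^{n-1}\|F\|^n_{\xi+3\gamma},\\
\tfrac1{n!}\|\mathcal E^{\rm tr}(X;F;\dots;F)\|'_\xi\le\|X\|'_{\xi+3\gamma}\big(\kappa\|F\|_{\xi+3\gamma}\big)^n .
\end{gather*}
Here $F$ appears $n$ times. The functional $X$ may contain fields of other sites, whose weights are unchanged.
\end{lem}

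The proof is in Appendix C.

The interaction is
\[
V=-i\la\int\bar\psi_\uparrow\psi_\uparrow\bar\psi_\downarrow\psi_\downarrow(0,z)\,dz .
\]
Its Wick-ordered version is
\[
e^{-\Delta_{\mathsf C}}V=-i\la\int(\bar\psi_\uparrow\psi_\uparrow-n)(\bar\psi_\downarrow\psi_\downarrow-n)\,dz,\qquad n(t)=-\CC_0^<(t,t).
\]
We identify a quadratic functional $\sum_{\sigma,m,m'}\iint\bar\psi_\sigma(m,z)\YY_{mm'}(z,z')\psi_\sigma(m',z')\,dz\,dz'$ with its family of kernels, and we put $\underline\YY=\sum\g^m\YY_{mm'}\g^{m'}$.

\begin{prop}\label{rg}
Let $\YY$ be quadratic, with causal kernels and $\|\YY\|_1\le A_0\la^2$. For small $\la$ there are a functional $W$ and a quadratic functional $\KK$ such that $\UU=e^{-\Delta_{\mathsf C}}V+\KK$ satisfies
\begin{equation}\label{cavity}
e^W=\Sh\,e^{\Delta_{\mathsf D}}e^{\UU+qW}.
\end{equation}
The kernels of $\KK$ are causal. Their restriction to a smaller horizon depends only on the restrictions of $\Si$ and $\YY$. In the norm $\|\cdot\|_1$,
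\begin{equation}\label{second}
\KK=\YY-q\Sh\YY+\la^2(K_{m+m'})_{m,m'}+O(C'|\la|^3).
\end{equation}
The correlation errors $E=e^{\Delta_{\mathsf C}}(\UU+qW)$ satisfy $\|E_k\|_1\le(C'|\la|)^{k/4}$ for every $k$.
\end{prop}

\begin{proof}
{\it Fixed point.} We first ignore constant terms. Take $\xi$ so large that $\xi_1:=\xi+5\gamma\le q^{1/16}\xi$, and set
\[
\NN(E)=e^{\Delta_{\mathsf C-\mathsf D}}\log\big(e^{\Delta_{\mathsf D}}\exp(e^{-\Delta_{\mathsf C}}E)\big)-E .
\]
By Lemma \ref{tree}, $\NN$ is holomorphic for $\kappa\|E\|_{\xi_1}<1/2$, and there $\|\NN(E)\|_\xi\le2\kappa\|E\|^2_{\xi_1}$. By the choice of weights, $\|\Sh F\|_{\xi_1}=\|F\|_{q^{-3/8}\xi_1}$. Therefore
\begin{equation}\label{gain}
\|q\Sh F_k\|_{\xi_1}\le q^{1-5k/16}\|F_k\|_\xi\le q^{-1/4}\|F_k\|_\xi\qquad(k\ge4).
\end{equation}
Consider, with an auxiliary parameter $w\in\mathbb C$, the equation for even $E$
\begin{equation}\label{fp}
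E=wV+w^2\YY-\NN(E)_2+q\Sh\big(E+\NN(E)\big)_{\ge4}.
\end{equation}
If $\|wV+w^2\YY\|_{\xi_1}\le1/C'$, its right side is a contraction of a small ball. The solution satisfies $\|E\|_{\xi_1}\le C\|wV+w^2\YY\|_{\xi_1}$, uniformly in $\xi$. Taking $w=1$ and $\xi=(C'|\la|)^{-1/4}$ gives the bound on $E_k$. From now on $\xi\le C'$ is fixed. The solution is then holomorphic for $|w|\le1/(C'|\la|)$.

At $w=1$ set
\[
F=e^{-\Delta_{\mathsf C}}E,\qquad W=\Sh\log e^{\Delta_{\mathsf D}}e^F,\qquad \UU=F-qW.
\]
Then \eqref{cavity} holds. By \eqref{inter}, $e^{\Delta_{\mathsf C}}W=\Sh(E+\NN(E))$. Hence \eqref{fp} gives $e^{\Delta_{\mathsf C}}\UU=V+\KK$, with
\[
\KK=\YY-q\Sh\YY-\NN(E)_2 .
\]
By symmetry, this functional is diagonal in the spin and independent of it.

{\it Second order.} The coefficient of $w$ in $E$ is $\sum_m(q\Sh)^mV$. Its $m$-th term is $q^{-m}$ times $V$ written in the fields of index $m$. At order $w^2$, the functional $\NN(E)_2$ consists of triple contractions of two such terms with $\mathsf C$, minus the same contractions with $\mathsf C-\mathsf D$. By \eqref{sunset}, its kernels are $-\la^2K_{m+m'}$. Cauchy's estimate in $w$ gives \eqref{second}.

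{\it Causality.} Each Taylor coefficient in $w$ is an absolutely convergent sum of connected graphs. Their points are integrated along the contour. Their lines are causal kernels, if we count $\YY$ as a line between two points. Change the branch of the latest point. No line changes, while $dz$ changes sign. Thus all contributions in which the latest point is internal cancel.

It follows that the ignored constants vanish, and that only times preceding the latest external point contribute. On that region no line depends on the branch of the latest external point. This proves the statements on causality and restriction.
\end{proof}

We define
\begin{equation}\label{defF}
\FF(\Si)=\underline\KK .
\end{equation}
By \eqref{alg}, this is a self-energy with $\|\FF(\Si)\|_S\le C'\la^2$.

Let $X$ be a polynomial in physical fields at finitely many contour points, with sites in a finite subtree $\Lambda$. Let $j_x$ be the number of neighbours of $x$ outside $\Lambda$. Define
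\begin{equation}\label{expect}
\langle X\rangle=\mathbb E\Big[X\exp\sum_{x\in\Lambda}\big(\UU+j_xW\big)(\psi_x)\Big].
\end{equation}
Integrating the leaves one at a time by the Markov property shows that $\mathbb E$ is bounded in $\|\cdot\|'_\xi$. The functionals $\UU$ and $W$ have finite norm at radius $\xi+4\gamma$, so the expansion of \eqref{expect} converges absolutely. By \eqref{cavity}, $\langle X\rangle$ does not depend on $\Lambda$. By causality, $\langle1\rangle=1$.

For a bound uniform in $T$, use the last inequality of Lemma \ref{tree} at each leaf. It costs a factor at most $2$ and reduces the radius from $\xi+3\gamma$ to $\xi$. The substitution $\Sh$ restores the radius. At the last site use the covariance $\mathsf C$. For a monomial $X$ we obtain
\begin{equation}\label{mom}
|\langle X\rangle|\le(C')^{|\Lambda|+\deg X},\qquad |\langle X\rangle-\mathbb E X|\le|\la|\,(C')^{|\Lambda|+\deg X}.
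\end{equation}
The second bound is Cauchy's estimate in $w$. Finally, $\FF(\Si)$ and $\langle X\rangle$ are holomorphic in $\Si$, being uniform limits of holomorphic maps.

\subsection{Step 2: Identification with the Hubbard dynamics}

For a local $X\in\mathfrak A_0$, let $X(z)$ be its normal-ordered form, with $a,a^*$ replaced by $\psi(0,z),\bar\psi(0,z)$.

\begin{prop}\label{ident}
Suppose that $\Si=\FF(\Si)$. Let $z,z'$ have times $t,s\in[0,T]$. Then $\langle X(z)\rangle=\omega_t(X)$. If $z\succ z'$ and $t\ne s$, then
\[
\langle X_1(z)X_2(z')\rangle=\omega_{f_0}\big(\alpha_t(X_1)\alpha_s(X_2)\big).
\]
\end{prop}

\begin{proof}
Let $\ell_t(X)=\langle X(t,+)\rangle$. By causality the branch is irrelevant and $\ell_0=\omega_{f_0}$. Choose $\Lambda$ to contain the support of $X$ and all its neighbours. Then $W$ does not occur at the sites of $X$.

Expand \eqref{expect} by Wick's rule. For fixed integration times, each term is piecewise Lipschitz in $t$. Apply the fundamental theorem of calculus, including the jumps, and then integrate. Differentiating one contraction costs a factor polynomial in the degree. The spare radius absorbs it, so this may be done term by term. By \eqref{dyson},
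\[
\partial_t(\CC_r\g^m)=\big(\delta_{r0}-i(h\CC)_r-\Si\,\CC_r\big)\g^m,\qquad (h\CC)_r=\int\e\,\phi_rG\,d\mu,
\]
and there is a similar equation in the second variable. We collect three kinds of contributions.

(i) The terms with $h$ give the commutator of $X$ with the hopping Hamiltonian.

(ii) The terms with $\Si$ replace a field $\psi_x$ of $X$ by $-\Si\psi_x$. The terms $\delta_{r0}\g^m$ acting on $\KK$ replace it by $\underline\KK\psi_x$. These cancel by \eqref{defF}. The same happens for $\bar\psi_x$.

(iii) The remaining terms are the jumps that occur when $(t,+)$ crosses a point of $e^{-\Delta_{\mathsf C}}V$. All contractions between that point and $X$ switch order simultaneously. By Wick's theorem for normal-ordered products, the jump is the normal-ordered form of
\[
i\la\sum_x\big[(n_{x\uparrow}-n(t))(n_{x\downarrow}-n(t)),X\big].
\]
The terms with $n(t)$ drop out because $X$ is gauge invariant.

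Therefore $\partial_t\ell_t(X)=\ell_t(i[H,X])$, and $\omega_t$ satisfies the same equations. Let $X$ be a normal-ordered monomial supported in a subtree with $k$ sites. Then $[H,X]$ is a combination of such monomials on subtrees with at most $k+1$ sites, with total coefficient at most $Ck$. By \eqref{mom},
\[
|\partial_t^n\ell_t(X)|\le(C')^{k+n}\,k(k+1)\cdots(k+n-1).
\]
So $\ell_t(X)$ is real analytic in $t$, and so is $\omega_t(X)$. They have the same derivatives at $0$, hence they coincide.

For two observables, apply this argument to the later time. At equal times, Wick's theorem gives as initial value the expectation of their product in contour order.
\end{proof}

The numbers $\omega_t(n_{x\uparrow})$ and $\omega_t(\mathfrak e_x)$ are constant in time. Indeed their derivatives are finite sums of expectations of currents between $x$ and other sites $y$, such as $2i[\mathfrak e_y,\mathfrak e_x]$. Each current is odd under an automorphism of $\mathbb T$ exchanging $x$ and $y$, and $\omega_t$ is invariant under that automorphism. We denote this conserved pair by $\pi_0$. It equals $\mm(f_0)+O(\la)$.

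\subsection{Step 3: The self-consistent propagator}

Fix a small $\eta>0$. From now on $C'$ may depend on $\eta$, while $C$ does not. The symbol $o(1)$ refers to $\la\to0$ at fixed $\eta$, uniformly in $T$, $\Si$ and the parameter $p$ below.

\subsubsection{Choice of the quadratic error}

Let $\Pi_r(X)=\sum_{m+m'=r}\g^mX\g^{m'}$. By \eqref{second}, in the norm $M$,
\begin{equation}\label{F2}
\FF(\Si)=\underline\YY-\g\,\underline\YY\,\g+\la^2\sum_r\Pi_r(K_r)+o(1).
\end{equation}
The last sum depends linearly on the long-time tails of $\g$, which the kinetic equation does not control. We use the free parameter $\YY$ to cancel this dependence. We also prepare the KMS symmetry needed in Step 4.

Let $\HH_p$ be the real vector space of causal convolution kernels of finite mass such that, for all $\nu\in\RR$,
\begin{equation}\label{Hp}
\hat X^\Ad(\nu)=-\overline{\hat X^\Rt(\nu)},\qquad [\hat X(\nu),\bn(f_p(\nu))]=0 .
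\end{equation}
The second condition says that $\hat X^<=-e^{\zeta-\beta\nu}\hat X^>$. Formula \eqref{sunset} shows that $K_r[f_\infty]\in\HH_{p_\infty}$.

\begin{lem}\label{smooth}
There is a closed disc $\mathcal P$ centred at $p_\infty$ on which $\|f_p-f_\infty\|\le\eta^2$. For $p\in\mathcal P$ there are causal convolution kernels $k_r(\tau,v)$, zero for $r>C'$, such that:

(i) their entries $\Rt,\Ad,<$ are Schwartz functions of $v$, continuous in $p$ and uniformly Lipschitz in $\tau$ in the Schwartz topology;

(ii) $\sum_r(r+1)^7|\!|\!|k_r-K_r[f]|\!|\!|\le\eta^2$;

(iii) for $\tau\ge C'$ they are independent of $\tau$ and belong to $\HH_p$.
\end{lem}

\begin{proof}
The curve $\tau\mapsto K_r[f(\tau)]$ has variation $O(q^{-r})$ in $L^1$. We may therefore discard large $r$. We cut off and mollify the remaining kernels in $v$, using one-sided mollifiers for the entries $\Rt$ and $\Ad$. Writing the curve as the integral of its derivative shows that the error tends to zero in $|\!|\!|\cdot|\!|\!|$.

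To obtain (iii), interpolate linearly, on a late unit interval, to the following kernel. Approximate $K_r^\Rt[f_\infty]$, which is $O(|v|^{-3})$, by an element of $C_c^\infty(0,\infty)$ in $L^2((1+v^2)dv)$. Define the other two entries by \eqref{Hp}. Multiplication by $f_p$ is bounded on $H^1(\RR)$ and strongly continuous in $p$, and $\|k\|_{L^1}\le C\|\hat k\|_{H^1}$. So the resulting kernel is as close to $K_r[f_\infty]$ in $L^1$ as we wish, if $\mathcal P$ is small.
\end{proof}

Take a smooth $\chi$ which is $0$ on $(-\infty,0]$ and $1$ on $[1,\infty)$. Set
\[
Z_r(t,s)=\chi(t)\Op(k_r)(t,s),\qquad \bar\Si=\sum_rU_r(i\partial_t)Z_r .
\]

\begin{lem}\label{gauge}
There is a quadratic $\YY$, independent of $\Si$, such that whenever $N(G)+M(\Si)\le C'$,
\[
M\Big(\sum_r\Pi_r(Z_r)+\underline\YY-\g\,\underline\YY\,\g-\bar\Si\Big)=o(1).
\]
It has finitely many nonzero kernels, each a real combination of the $(i\partial_t)^jZ_r$.
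\end{lem}

\begin{proof}
Let $Z$ denote any kernel $(i\partial_t)^jZ_r$. Write $X\sim X'$ if $X-X'=\g Y\g-Y+o(1)$, where $Y$ is a finite real combination of terms $\g^mZ\g^{m'}$. This relation is preserved by multiplication by $\g$ on either side.

We have $M(\Si Z)\le C'\la^2$. So \eqref{ric} gives
\[
i\partial_tZ\sim\g(i\partial_tZ)\g\sim Z\g+\g^2Z\g\sim Z\g+\g Z .
\]
Left and right multiplications commute, so
\[
\Pi_{r+1}(Z)=\Pi_r(\g Z+Z\g)-\Pi_{r-1}(\g Z\g)\sim\Pi_r(i\partial_tZ)-\Pi_{r-1}(Z).
\]
This is the recurrence $U_{r+1}=\e U_r-U_{r-1}$. Hence $\Pi_r(Z)\sim U_r(i\partial_t)Z$, with coefficients in $Y$ that do not depend on $\Si$.
\end{proof}

We fix this $\YY$. It satisfies $\|\YY\|_1\le C'\la^2$.

\subsubsection{Expansion around the kinetic solution}

Let $\mathcal B$ be the ball of self-energies with $M(\Si-\bar\Si)<\eta$.

\begin{lem}\label{prop}
For $\eta$ and then $\la$ small enough, $N(G-\bar G)\le C\eta$ for all $\Si\in\mathcal B$.
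\end{lem}

\begin{proof}
Let $\tilde\Theta=\sum_rU_r\hat k_r$, so that $\|\tilde\Theta-\Theta\|\le C\eta^2$. Put
\[
X=\bar\Si-\la^21_{t>0}\tilde\Theta(\la^2t)\delta(t-s).
\]
Then $M(X)\le C'$. We claim that $N(\bar GX\bar G)\le C'\la^2$. By causality it suffices to prove this with $T=\infty$.

Write $\bar G(t,v)=e^{-i\e(t-v)}b(t,v)$. In $\int\bar G(t,v)\bar\Si(v,v')\,dv$, replace $b(t,v)$ by $b(t,v')$. The result cancels the time-local part of $X$, apart from a rapidly decaying layer near $v'=0$ of total mass at most $C'\la^2$.

The error in the replacement is bounded by the variation of $b(t,\cdot)$ between $v$ and $v'$. For $t\in I_i$, its variation on $I_k$, including the jump, is at most $Ce^{-c|i-k|}$. The kernel $\la^{-2}\bar\Si$ decays rapidly in $v-v'$. Hence the matrix
\[
\sup_{t\in I_i}\int_{I_k}\|(\bar GX)(t,v')\|\,dv'
\]
has row and column sums at most $C'\la^2$. This controls the first two terms of $[\bar GX\bar G]_{ij}$. For the third, argue in the same way with $X\bar G$, using the Lipschitz dependence of $k_r$ on $\tau$. The claim follows.

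The propagator of $\Si^{\rm kin}+X$ is $G^\circ=\sum_n(-\bar GX)^n\bar G$. Its $n$-th term contains $\lceil n/2\rceil$ disjoint factors $\bar GX\bar G$. Therefore $N(G^\circ-\bar G)=o(1)$. Finally $M(\Si-\Si^{\rm kin}-X)\le\eta+C\eta^2$, and a Neumann series based on \eqref{alg} finishes the proof.
\end{proof}

Thus Step 1 applies throughout $\mathcal B$. Set
\[
u=f^\Si-f,\qquad \pi^\Si(\tau)=\big(\langle n_{x\uparrow}(t,+)\rangle,\langle\mathfrak e_x(t,+)\rangle\big).
\]
Note that $\|u\|\le C\eta$. With $\bar g_0=1$ and $\bar g_m=-i\int\rho_m\bar G\,d\e$ for $m\geq1$, define the linear map
\[
\mathcal Du=\sum_{m,m'}\bar g_m\Op\big(K'_{m+m'}[f]u\big)\,\bar g_{m'} .
\]
By Lemma \ref{dom}, or by the bounded variation of $f$ and \eqref{disp}, the two undifferentiated factors in $K_r'[f]u$ have an integrable majorant independent of $\tau$. Hence $M(\mathcal Du)\le C\sup\|u\|$.

\begin{prop}\label{exp}
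For $\la$ small and all $\Si\in\mathcal B$,
\begin{align}
\FF(\Si)&=\bar\Si+\mathcal Du+\Rm_1(\Si),\label{E1}\\
\la^{-2}[\FF(\Si),G]^<(t,t)&=Q(f)+L(\tau)u+\Rm_2(\Si),\label{E2}\\
\pi^\Si&=\pi_0+\mm(u)+\Rm_3(\Si).\label{E3}
\end{align}
The remainders are at most $C\eta^2$ in the norms $M$, $\sup_j\int_{j-1}^j\|\cdot\|\,d\tau$ and $\sup_\tau|\cdot|$, respectively. On the concentric ball of radius $\eta/2$ they are Lipschitz with constant $C\eta$.
\end{prop}

\begin{proof}
Integrating \eqref{dyson} and \eqref{exact} over an interval of length $|v|$ gives, for $j\geq1$ and times within the horizon,
\begin{equation}\label{slow}
\la^2\int_{I_j}\Big(\big\|G(t+v,t)-G^0[f^\Si(\la^2t)](v)\big\|+\big\|f^\Si(\la^2(t+v))-f^\Si(\la^2t)\big\|\Big)dt\le C'\la^2|v| .
\end{equation}
The same holds for $\bar G$ and $f$. Below, the sums over $r$ converge because $q^{-r}$ beats the polynomial factors in \eqref{alg}.

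Expand the cubic expression $K_r$ in powers of $G-\bar G$. In the terms of degree two and three, bound two factors $G-\bar G$ in the supremum norm and the remaining factor in $\|\cdot\|_S$. These terms contribute at most $C\eta^2$ to \eqref{F2}.

The terms of degree zero and one have integrable majorants in $t-s$, by Lemma \ref{dom}. By \eqref{slow} and dominated convergence, their contribution to $\la^2K_r$ is $\Op(K_r[f]+K'_r[f]u)+o(1)$. Lemmas \ref{smooth} and \ref{gauge} now give
\[
\FF(\Si)-\bar\Si=\sum_r\Pi_r\big(\Op(K_r'[f]u)\big)+O(\eta^2)+o(1).
\]
Replacing $\g^m$ by $\bar g_m$ costs another $C\eta^2$. This proves \eqref{E1}.

For any $X$ and $G$ we have
\[
\int_{I_j}\|[X,G]^<(t,t)\|\,dt\le C\sup\|G\|\sum_k\big(|X|_{jk}+|X|_{kj}\big).
\]
So the left side of \eqref{E2} equals $\la^{-2}([\bar\Si,G]+[\mathcal Du,\bar G])^<(t,t)+O(\eta^2)$. All the kernels making up $\bar\Si$ and $\mathcal Du$ have integrable majorants. By \eqref{slow}, we may freeze their slow arguments at $\tau$, with error $o(1)$, and then apply \eqref{onshell}.

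The first commutator gives $[\Theta(\tau),\bn(f+u)]^<+O(\eta^2)$. In the second, the frozen $\bar g_m$ has a symbol with diagonal entries $e^{-im\vartheta}$ and $e^{im\vartheta}$, and this symbol commutes with $\bn(f)$. Since $[\hat X,\bn]$ is strictly upper triangular and $\sum_{m+m'=r}e^{i(m'-m)\vartheta}=U_r$, the second commutator gives
\[
\sum_rU_r\big[\widehat{K'_r[f]u},\bn(f)\big]^<=\big[\Theta'[f]u,\bn(f)\big]^< .
\]
By \eqref{theta}, the two contributions add up to $Q(f)+L(\tau)u$. This proves \eqref{E2}.

Equation \eqref{E3} follows from \eqref{mom}. The remainders are holomorphic on $\mathcal B$, so Cauchy's estimate gives the Lipschitz bounds.
\end{proof}

\subsubsection{Proof of Theorem \ref{thm2}}

We construct, by induction on the integer $T$, a solution of $\Si=\FF(\Si)$ with $M(\Si-\bar\Si)\le\eta/8$. For $T=0$ take $\Si=0$.

Given a solution with horizon $T$, extend it to the strip $T<\max(t,s)\le T+1$ as $\bar\Si+X$, where $X$ has total mass less than $\eta/2$. This extension lies in $\mathcal B$. By causality, the equation continues to hold outside the strip. On the strip, $\FF(\Si)-\bar\Si$ has total mass at most $C'\la^2$, by the bound in $\|\cdot\|_S$. It is also holomorphic in $X$. It therefore defines a contraction on the ball of mass $\eta/4$. We obtain a solution in $\mathcal B$ with horizon $T+1$.

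For this solution, Proposition \ref{ident} gives $\pi^\Si=\pi_0$. Hence $|\mm(u)|\le C\eta^2$ by \eqref{E3}. By \eqref{exact} and \eqref{E2}, $\partial_\tau u=Lu+\Rm_2$. Then \eqref{stab} and \eqref{E1} yield
\begin{equation}\label{close}
\sup\|u\|\le C\eta^2,\qquad M(\Si-\bar\Si)\le C\eta^2\le\eta/8
\end{equation}
for small $\eta$. This closes the induction and defines $\Si$ for $T=\infty$.

For a local $X\in\mathfrak A_0$, Proposition \ref{ident}, \eqref{mom} and \eqref{close} give
\[
\sup_{t\ge0}\big|\omega_t(X)-\omega_{f(\la^2t)}(X)\big|\le C_X\eta^2+o(1).
\]
Let $\la\to0$ and then $\eta\to0$. Density and gauge invariance extend the result to $\mathfrak A$. \qed

\subsection{Step 4: The thermal solution}

We now use the \emph{stationary version} of Steps 1 and 3. All times range over $\RR$, the blocks are indexed by $\mathbb Z$, and all kernels are convolution kernels. The curve $f(\tau)$ is replaced by $f_\infty$, the $k_r$ by their final values, and the cutoffs at time zero are removed. We mark these objects by a star.

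The Neumann series in Lemma \ref{prop} define $G_*$. It solves \eqref{dyson}, so
\[
\hat G_*(\nu)=\big(i\e-i\nu+\hat\Si_*(\nu)\big)^{-1}.
\]
Lemma \ref{markov} remains valid; see Appendix B. We define $\FF_*$ and $\langle\cdot\rangle_*$ by their connected expansions. All our bounds on these were uniform in the length of the time interval. Hence \eqref{mom} and \eqref{E1} hold with the same proofs.

\begin{lem}[KMS symmetry]\label{flip}
If $\Si_*\in\mathcal B_*\cap\HH_p$, then $\FF_*(\Si_*)\in\HH_p$. Let $X_1,X_2\in\mathfrak A_0$ be monomials in $a,a^*$. Then $\langle X_1(z)\rangle_*$ is real, and the functions
\[
F^>(t)=\langle X_1(t,-)X_2(0,+)\rangle_*,\qquad F^<(t)=\langle X_1(t,+)X_2(0,-)\rangle_*
\]
satisfy $\hat F^<=e^{-\beta\nu}\,\overline{\hat F^>}$.
\end{lem}

\begin{proof}
Let $X^{ab}$, with $a,b=\pm1$, be the branch components of a causal convolution kernel. Then $X\in\HH_p$ if and only if
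\begin{equation}\label{fl}
\hat X^{-a,-b}(\nu)=\big(-e^{\zeta-\beta\nu}\big)^{(b-a)/2}\ \overline{\hat X^{ab}(\nu)}\qquad\text{for all }a,b .
\end{equation}
Indeed $X^{++}=X^<+X^\Rt$, $X^{--}=X^<-X^\Ad$, $X^{-+}=X^>$ and $X^{+-}=X^<$, so \eqref{Hp} implies \eqref{fl}. Conversely, \eqref{fl} makes $\hat X^>+\hat X^<=\hat X^{++}+\hat X^{--}$ real. This gives $(1+e^{\zeta-\beta\nu})\operatorname{Im}\hat X^>=0$, and \eqref{Hp} follows.

The space $i\HH_p$ is a real algebra. The formula for $\hat G_*$ shows that it contains $\g$. So all covariances and all kernels of $\YY_*$ belong to $\HH_p$.

Consider one connected graph, regarding each $X_i$ as a single point. Its self-contractions are real constants. Convolve all its other lines with one real, even, band-limited approximate identity. This preserves \eqref{fl}, and it can be removed afterwards because the lines are bounded and integrable. We may thus compute the graph in frequency variables.

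Now change the branch of every point. Each interaction factor $\mp i\la$ is conjugated. Each line is conjugated and multiplied by the factor in \eqref{fl}. Frequency and particle number are conserved at every point, so the product of these factors depends only on the total flow between the two branches.

For a quadratic kernel, this flow is that of a single line, and we recover \eqref{fl}. Hence the kernels of $\KK_*$, and therefore $\FF_*(\Si_*)$, lie in $\HH_p$. For one gauge-invariant observable the factor is $1$. For two such observables on opposite branches it is $e^{-\beta\nu}$. Graphs which do not connect them contribute the same real constant to $F^>$ and $F^<$. Summing the uniformly convergent expansion in $w$ proves the lemma.
\end{proof}

\begin{prop}\label{stat}
For small $\la$ there are $p\in\mathcal P$, with $p=p_\infty+o(1)$, and $\Si_*\in\HH_p$ such that
\[
\Si_*=\FF_*(\Si_*),\qquad M(\Si_*-\bar\Si_*)\le\eta/8,\qquad \pi^{\Si_*}=\pi_0 .
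\]
\end{prop}

\begin{proof}
Fix $p\in\mathcal P$. Let $\Si_*\in\mathcal B_*$ satisfy the second condition in \eqref{Hp}, which is complex linear. Then $G_*$ satisfies it too:
\[
(1-f_p)\hat G_*^<+f_p\hat G_*^>=0 .
\]
Multiply by a function of $\nu$ in $C_c^\infty(\RR)$ which equals $1$ on $J$, and integrate. By \eqref{slow} and stationarity, $\|G_*(v)-G^0[f^{\Si_*}](v)\|\le C'\la^2|v|$. We obtain
\begin{equation}\label{pin}
\|f^{\Si_*}-f_p\|=\big\|(1-f_p)f^{\Si_*}-f_p(1-f^{\Si_*})\big\|\le C'\la^2 .
\end{equation}
Thus $\|u\|\le2\eta^2$, and \eqref{E1} gives $M(\FF_*(\Si_*)-\bar\Si_*)\le C\eta^2$ on this complex ball. Since $\bar\Si_*\in\HH_p$, Cauchy's estimate and Lemma \ref{flip} show that $\FF_*$ is a contraction of the ball of radius $\eta/8$ about $\bar\Si_*$ in $\HH_p$.

The iterates starting from $\bar\Si_*$ are continuous in $p$ and converge uniformly. So the fixed point is continuous in $p$. The map $p\mapsto\pi^{\Si_*}$ is then continuous, and it takes values in $\RR^2$ by Lemma \ref{flip}. By \eqref{pin} and \eqref{mom}, it equals $\mm(f_p)+o(1)$.

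The map $p\mapsto\mm(f_p)$ is a diffeomorphism onto its image, and $\pi_0=\mm(f_{p_\infty})+o(1)$. Brouwer's theorem provides the required $p$.
\end{proof}

\subsection{Completion of the proof of Theorem \ref{thm1}}

Fix $\eta$ small and then $\la$ small. Take $p$ and $\Si_*$ from Proposition \ref{stat}. Let $\Si$ be the solution of Step 3 for this value of $p$, with $T=\infty$. By Lemma \ref{smooth}(iii), $\bar\Si=\bar\Si_*$ and $\YY=\YY_*$ when both times are large. Define
\[
M_\infty(X)=\lim_{T_1\to\infty}M(1_{t,s>T_1}X),
\]
and define $N_\infty$ in the same way.

\begin{lem}[loss of memory]\label{fade}
Let $\Si'\in\mathcal B$ satisfy $M_\infty(\Si'-\Si_*)=0$. Then $M_\infty(\FF(\Si')-\Si_*)=0$. Moreover, the expectations built from $\Si'$ converge to $\langle\cdot\rangle_*$ when all their time arguments are translated to $+\infty$.
\end{lem}

\begin{proof}
The propagator, the map $\FF$ and the expectations are given by uniformly convergent series: the two Neumann series of Lemma \ref{prop}, the Taylor series in $w$, and the sums over the indices $m$. These series have the same terms in the two problems. It suffices to compare one term, which is an integral over a finite connected graph.

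Fix $T_1$. For each factor, the contribution of the times $s\le T_1$ to a row or column tends to zero as the index of that row or column tends to $+\infty$. For stationary factors this is the tail of a convergent sum. For the other factors it holds because only finitely many blocks precede $T_1$, and each row and column of a block matrix is summable.

Follow a spanning tree from a late point of the graph. By the previous observation, the region where some time is at most $T_1$ contributes nothing in the limit. On the remaining region, replace the factors one at a time by their stationary counterparts.

For the Neumann series, the errors vanish as $T_1\to\infty$, by the hypothesis and because $N_\infty(\bar G-\bar G_*)=0$. The latter follows from the proof of Lemma \ref{dom}. Thus $N_\infty(G'-G_*)=0$. This in turn makes the errors vanish for the other series.
\end{proof}

Let $\delta=M_\infty(\Si-\Si_*)$, and suppose that $\delta>0$. Let $\Si'$ equal $\Si_*$ for $t,s>T_1$, and $\Si$ elsewhere. For large $T_1$,
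\[
M(\Si'-\bar\Si)\le\eta/4,\qquad M(\Si-\Si')\le2\delta .
\]
Lemma \ref{fade} gives $M_\infty(\FF(\Si')-\Si')=0$ and $\pi^{\Si'}(\tau)\to\pi_0$.

Put $\tilde u=f^\Si-f^{\Si'}$. By \eqref{exact} and \eqref{E2},
\[
\partial_\tau\tilde u=L(\tau)\tilde u+\Rm_2(\Si)-\Rm_2(\Si')+\la^{-2}[\FF(\Si')-\Si',G']^<(t,t).
\]
The integral of the norm of the last term over $[j-1,j]$ tends to zero. The Lipschitz bounds of Proposition \ref{exp} are uniform in $T$, so they hold for $T=\infty$. They bound the difference of the $\Rm_2$ by $C\eta\delta$. With \eqref{E3}, they also give $\limsup|\mm(\tilde u)|\le C\eta\delta$.

Proposition \ref{kin} now yields $\limsup\|\tilde u\|\le C\eta\delta$. Finally, by \eqref{E1},
\[
\delta=M_\infty\big(\FF(\Si)-\FF(\Si')\big)\le C\limsup\|\tilde u\|+C\eta\delta\le C\eta\delta .
\]
This is impossible for small $\eta$. Hence $\delta=0$.

We can therefore apply Lemma \ref{fade} to $\Si$ itself. By Proposition \ref{ident}, $\omega_t(X)\to\langle X(z)\rangle_*$ for every local $X\in\mathfrak A_0$. By density and gauge invariance, $\omega_t$ converges on $\mathfrak A$ to an invariant state $\omega_\infty$, with the conserved densities $\pi_0$. In the same way, the functions $F^>$ and $F^<$ of Lemma \ref{flip} are the two-time functions of $\omega_\infty$.

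It remains to remove the complex conjugation in that lemma. Let $\mathsf t$ be the antilinear automorphism of $\mathfrak A$ fixing all $a_{x\sigma}$. It satisfies $\mathsf t\alpha_t=\alpha_{-t}\mathsf t$. Since $\omega_\infty$ is real on monomials, $\omega_\infty\circ\mathsf t=\overline{\omega_\infty}$. Thus $\overline{F^>(t)}=F^>(-t)$, which means that $\hat F^>$ is real.

So \eqref{kms} holds for monomials, with $\beta_\la$ the first component of $p$. It extends to $\mathfrak A_0$ by linearity and density. \qed

\subsection{Concluding remarks}\label{sec:rem}

The tree enters through the Markov property of Section \ref{sec:gauss} and the gain \eqref{gain}. On $\mathbb Z^d$ a single edge does not separate the lattice, and we have no substitute for either fact. The present argument says nothing about that case.

The threshold $\la_0$ depends on $f_0$ through the damping and relaxation rates in Proposition \ref{kin}. We do not claim that it is uniform as the final temperature tends to zero.

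\appendix

\section{The kinetic equation}

We prove Proposition \ref{kin}.

\medskip\noindent{\it The collision kernel.}
The series for $\Phi$ converges in a complex neighbourhood of $J^4$, so $\Phi$ is analytic. For $\e_i\in J$, the kernel $\phi_{\mathrm{dist}(x,y)}(\e_i)$ is positive definite. So is a product of three such kernels, and $\Phi(\cdot,\e_1,\e_2,\e_3)$ is the symbol of this product. Hence $\Phi\ge0$.

If $\e_2=\e_1$ and $\e_3=\e$, all terms of the series are nonnegative, so $\Phi\ge1$. For each $\e\in J$ the resonant set is a nondegenerate convex polygon containing such points. By analyticity, $\Phi>0$ almost everywhere on it. In particular $Q^\pm[f_\infty]>0$.

\medskip\noindent{\it Existence.}
The estimate following \eqref{sunset} gives, for functions with values in $[0,1]$,
\begin{equation}\label{smoothing}
\|Q^\pm[f]\|\le C,\qquad\|Q^\pm[f]-Q^\pm[\tilde f]\|\le C\|f-\tilde f\|_{L^2(\mu)} .
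\end{equation}
Since $Q^\pm\ge0$, the local solution in $\Aa$ satisfies $0<f<1$. By \eqref{smoothing} it is global. The function
\[
p\mapsto\int\big(\log(1+e^{\zeta-\beta\e})-(\zeta-\beta\e)f_0\big)\,d\mu
\]
is coercive and has a positive definite Hessian. Its minimum is $p_\infty$. This also shows that $p\mapsto\mm(f_p)$ is a diffeomorphism onto its image.

\medskip\noindent{\it Uniform positivity.}
The entropy $\mathsf S(f)=-\int(f\log f+(1-f)\log(1-f))\,d\mu$ is nondecreasing, by the usual symmetrization. So for every $\tau_0$ there is a set $B\subset[-2+c,2-c]$, of Lebesgue measure at least $c$, on which $c\le f(\tau_0)\le1-c$. By \eqref{smoothing}, these bounds persist on $[\tau_0,\tau_0+2]$ with a smaller $c$.

For small $\ell$, choose an interval of length $\ell$ in which $B$ has relative measure at least $c$. Let $k$ be the normalized autocorrelation of the indicator of that part of $B$. After rescaling to $\ell=1$, it satisfies
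\[
\max(0,1-\nu^2/2)\le\hat k(\nu)\le1-c\min(\nu^2,1),\qquad\int\hat k\le C .
\]
Hence the rescaled $k^{*n}$ is at least $cn^{-1/2}$ at zero, and its oscillation on $[-2,2]$ is $O(n^{-3/2})$. Fix $n$, independent of $\ell$ and $\tau_0$, such that $k^{*n}\ge c/\ell$ on $[-2\ell,2\ell]$.

Let $J_\ell=[-2+(n+1)\ell,\,2-(n+1)\ell]$. Fix $\ell$ so small that $J_\ell\supset B$, that $\Phi\ge1/2$ at resonances with $|\e_1-\e_2|\le\ell$, and that
\[
\inf_{\e\in J}\int_{J_\ell^3}\Phi\,\delta(\e+\e_1-\e_2-\e_3)\,d\mu^{\otimes3}>0 .
\]
Restricting $\e_1$ and $\e_2$ to the chosen part of $B$ gives
\[
\partial_\tau f\ge-Cf+c\,k*(1_{J_\ell}f),
\]
and the same inequality for $1-f$. A bounded number of iterations gives $c\le f\le1-c$ on $J_\ell$ during $[\tau_0+1,\tau_0+2]$. Then $Q^\pm\ge c$ on all of $J$ during that interval. We conclude that $c\le f\le1-c$ on $J$ for all times.

\medskip\noindent{\it Convergence.}
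Consider the quadratic form
\[
\mathcal Q(\varphi)=\int\Phi\,\delta(\e+\e_1-\e_2-\e_3)\,|\varphi+\varphi_1-\varphi_2-\varphi_3|^2\,d\mu^{\otimes4}.
\]
Its operator on $L^2(\mu)$ is a strictly positive multiplication plus an integral operator with bounded kernel. If $\mathcal Q(\varphi)=0$, the increments of $\varphi$ are almost everywhere independent of the base point, so $\varphi$ is affine. Therefore $\mathcal Q$ controls the squared distance to the affine functions.

Let $\varphi=\log(f/(1-f))$. By uniform positivity, $\partial_\tau\mathsf S\ge c\,\mathcal Q(\varphi)$. The difference $f-f_\infty$ is orthogonal to affine functions, so
\[
c\|f-f_\infty\|_{L^2(\mu)}^2\le\int\varphi\,(f-f_\infty)\,d\mu\le C\,\mathcal Q(\varphi)^{1/2}\|f-f_\infty\|_{L^2(\mu)} .
\]
Also $\mathsf S(f_\infty)-\mathsf S(f)$ is comparable to $\|f-f_\infty\|^2_{L^2(\mu)}$. Hence $f$ converges exponentially in $L^2(\mu)$.

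By \eqref{smoothing}, the coefficients $Q^\pm[f]$ converge exponentially in $\Aa$, to strictly positive limits. Regard \eqref{BE} as a linear equation with these coefficients. The spectral radius formula then gives exponential convergence of $f$ and $\partial_\tau f$ in $\Aa$.

\medskip\noindent{\it Stability.}
The operator $L_\infty=Q'(f_\infty)$ is multiplication by $-(Q^++Q^-)[f_\infty]$ plus a compact operator on $\Aa$. Indeed each term of $S'_r[f_\infty]u$ is a fixed $L^1$ function times $\int u\,\phi_re^{\pm i\e v}d\mu$. For $\|u\|\le1$, these last functions are bounded and equicontinuous.

Outside a compact negative interval, the spectrum of $L_\infty$ therefore consists of isolated eigenvalues of finite multiplicity. On $L^2(\mu/(f_\infty(1-f_\infty)))$, the operator $-L_\infty$ is self-adjoint, with form comparable to $\mathcal Q(u/(f_\infty(1-f_\infty)))$. So these eigenvalues are nonpositive, and zero is semisimple with eigenspace $f_\infty(1-f_\infty)\operatorname{span}\{1,\e\}$.

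The spectral projection onto this eigenspace is determined by $\mm(u)$. On its complement, $e^{\tau L_\infty}$ decays exponentially in $\Aa$. Since $L(\tau)\to L_\infty$, Duhamel's formula gives \eqref{stab} and its asymptotic version beyond a fixed time. Gronwall's inequality covers the initial interval. \qed

\section{Proof of Lemma \ref{markov}}

The Stieltjes transform of $\rho_m$ is $g(w)^m$, where $g$ is that of $\rho_1$. Let $\mathsf R$ be holomorphic near $J$. Cauchy's formula gives
\[
\iint\rho_m(\e)\rho_n(\e')\frac{\mathsf R(\e)-\mathsf R(\e')}{\e-\e'}\,d\e\,d\e'=\frac1{2\pi i}\oint g^{m+n}\,\mathsf R\,dw=\int\rho_{m+n}\mathsf R\,d\e .
\]
Suppose also that $\mathsf R(\e)-\mathsf R(\e')=(\e-\e')\mathsf R(\e)\mathsf R(\e')$. Then $\int\rho_m\mathsf R=(\int\rho_1\mathsf R)^m$. In the stationary case, apply this to the matrix $\mathsf R=-i\hat G_*(\nu)$.

In the other case write $f_0=\hat\varphi$ on $J$, with $\varphi\in L^1$, and extend $\Si$ by zero beyond the horizon. We have $G=G^0-G^0(\Si-\Si G\Si)G^0$. By \eqref{disp}, $\Gamma_m$ depends continuously, in $\|\cdot\|_S$, on $\varphi\in L^1$ and on $\Si$ in total mass. We may thus assume that both have compact support.

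Let $\mathsf V$ be the upper triangular matrix with unit diagonal whose corner entry is convolution by $\varphi$. Then
\[
G^0=\mathsf V\operatorname{diag}(G^{0,\Rt},G^{0,\Ad})\,\mathsf V^{-1}.
\]
So $\mathsf V^{-1}G\mathsf V$ is the Dyson series of this diagonal kernel with the compactly supported perturbation $\mathsf V^{-1}\Si\mathsf V$. This series is entire in $\e$, and its compositions involve only bounded time intervals. By \eqref{dyson}, $\mathsf R=-i\mathsf V^{-1}G\mathsf V$ satisfies the resolvent identity above. Since $\mathsf V$ does not depend on $\e$, the lemma follows. \qed

\section{Graph expansion}

We use two published results. Say that a covariance $\mathsf K$ has \emph{determinant bound} $\gamma$ if
\[
\big|\det\big(\langle p_i,p'_j\rangle\,\mathsf K(a_i,b_j)\big)_{i,j\le n}\big|\le\gamma^{2n}
\]
for all $n$, all labels $a_i,b_j$ and all unit vectors $p_i,p'_j$.

\smallskip\noindent(a) \cite{dSPS} Let $\mathsf K$ be a finite sum of kernels of the form $\langle v_a,v'_b\rangle$ or $1_{z_a\succ z_b}\langle v_a,v'_b\rangle$, where $\succ$ is a total order. If the vectors in the $l$-th kernel have norm at most $\gamma_l$, then $\mathsf K$ has determinant bound $\sum_l\gamma_l$.

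\smallskip\noindent(b) \cite{GK,Le} If $\mathsf K$ has determinant bound $\gamma$, the truncated expectation of $n$ monomials containing $k$ fields in total is at most
\[
\gamma^{k-2(n-1)}\sum_{\mathcal T}\prod_{l\in\mathcal T}|\mathsf K_l| .
\]
The sum runs over the sets $\mathcal T$ of $n-1$ contractions which connect the monomials.

\begin{proof}[Proof of Lemma \ref{tree}]
Divide each generator by $q^{m/8}$. Each of the three covariances then has the form $\int\varrho_{mm'}(\e)\,G\,d\e$, with $|\varrho_{mm'}|\le Cq^{-(m+m')/8}$. By \eqref{alg}, its norm $\|\cdot\|_S$ is at most some $\kappa_0\le C'$, uniformly in $m,m'$.

Let $G_1$ be the propagator of the time-local kernel
\[
\Si_1=\la^21_{t>0}\,\delta(t-s)\begin{pmatrix}1&-2f_0\\0&-1\end{pmatrix}.
\]
As in \eqref{barG}, $G_1=e^{-\la^2|t_+-s_+|}G^0$. The exponential is a positive definite kernel, so $G_1$ has the form required in (a).

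With $X=\Si-\Si_1$ and $X'=X-XGX$, we have $G=G_1-G_1X'G_1$ and $M(X')\le C'$. Each entry of $G_1X'G_1$ is a sum of scalar products in $L^2$ of the measure $\|X'\|$. The squared norms of the vectors are at most
\[
C\sup_i\sum_{k,l}e^{-2|i-k|}\big(|X'|_{kl}+|X'|_{lk}\big)\le C' .
\]
Finally, $\varrho_{mm'}$ is the scalar product in $\ell^2$ of the $m$-th basis vector with the bounded vector $\varrho_{\cdot\,m'}$. Take tensor products and integrate in $\e$. By (a), the covariances have a determinant bound $\gamma\le C'$.

The estimate for $e^{\pm\Delta}$ follows by choosing the contracted fields. For the truncated convolutions, use (b) and integrate along the tree from the leaves. The root is the monomial containing the fixed time, or the monomial of $X$. Each line costs $\kappa_0$.

There are $(n-2)!/\prod_i(l_i-1)!$ trees with degrees $l_1,\dots,l_n$. In a monomial of degree $k$, the $l$ tree fields can be assigned in $k!/(k-l)!$ ways. Each other field is either external or in the determinant, and contributes $\xi+\gamma$. Now $\sum_il_i=2(n-1)$ and
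\[
\sum_{l\ge1}l\binom kl\gamma^l(\xi+\gamma)^{k-l}\le(\xi+3\gamma)^k .
\]
Both remaining inequalities follow, with $\kappa=C\kappa_0/\gamma^2$.
\end{proof}

\end{document}
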